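# Resonance windows in the kink-antikink collision for the double sine-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the collision of a kink and an antikink with low speed for the double sine-Gordon equation in dimension $1+1$. For small coupling, we prove that this collision has resonance windows: intervals of incoming speeds for which the kinks meet exactly $n$ times and then separate forever. Every $n$ occurs. In the limit of small coupling, the windows accumulate at a positive rescaled critical speed and form a nested hierarchy of infinite depth. The proof derives a finite-dimensional system which remains valid through the collisions, using a higher conservation law of the sine-Gordon equation to control the radiation. We then show that this system transfers energy to the internal mode even at zero speed.

## 1. Introduction

### 1.1. Background

For $0<\varepsilon<1$ and $U(\phi)=1-\cos\phi+4\varepsilon^2(1-\cos\frac\phi2)$, the double sine-Gordon model is the equation
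$$\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0,\qquad (t,x)\in\mathbb R\times\mathbb R.\tag{1.1}$$
It is globally well-posed and preserves the energy $E=\int\frac12(\phi_t^2+\phi_x^2)+U(\phi)\,dx$. Its vacua are the multiples of $4\pi$. Let $K(x)=4\arctan e^x$ be the sine-Gordon kink. The kink of (1.1) is
$$H(x)=K(mx+R)+K(mx-R),\qquad m=\sqrt{1+\varepsilon^2},\quad \sinh R=1/\varepsilon,$$
and we denote its energy by $M$. It consists of two *subkinks*, whose relative oscillation is its internal mode.

**Definition 1.1.** For $0<v<1$ and $\gamma=(1-v^2)^{-1/2}$, the *incoming pair* $\phi_v$ is the solution of (1.1) whose difference with $H(\gamma(x-vt))-H(\gamma(x+vt))$ decays exponentially in the energy norm as $t\to-\infty$. It *escapes after $n$ bounces* if $t\mapsto\phi_v(t,0)$ crosses the interval $[-3\pi,3\pi]$ exactly $n$ times and, for some $c>0$ and all large $t$,
$$|\phi_v(t,x)-(-1)^n4\pi|\le1\quad\text{for }|x|\le ct.$$

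Chen and Jendrej [6] proved that $\phi_v$ exists and is unique, so it is even in $x$. They also proved exponential decay of the derivatives of the difference. In particular, the convergence holds in $H^2\times H^1$. For odd $n$ the kinks pass through each other, and for even $n$ they are reflected.

Simulations show that kink-antikink collisions depend on $v$ in an intricate way. Below a critical speed, the kinks fail to separate after their first meeting, but in narrow windows they escape after two or more. This was analyzed by Campbell, Schonfeld and Wingate [5] for the $\phi^4$ model, and by Campbell, Peyrard and Sodano [4] for (1.1). They attributed the windows to a reversible exchange of energy with the internal mode. See [3] for the nested structure, [7] for the $\phi^6$ model and [8] for later simulations of (1.1). Goodman and Haberman [10] explained the windows by an asymptotic analysis of collective coordinate models, and a critical speed was obtained rigorously for a model of this type in [9]. These models are not rigorously derived from the field equations.

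For non-integrable equations themselves, the rigorous descriptions concern a single encounter. Martel and Merle [15] described the collision of two nearly equal solitons of the quartic gKdV equation. Moutinho [17] proved that two slow kinks of the $\phi^6$ model bounce once and separate, with a defect smaller than any power of the speed. Jendrej, Kowalczyk and Lawrie [11] and Jendrej and Lawrie [12] described kinks and antikinks which attract each other while they remain far apart. We know of no published proof of a resonance window for a kink-antikink collision. Here we prove their existence, for every number of bounces, in the model of [4].

### 1.2. Main Results

We use the notation
$$\Lambda=\log(2/\varepsilon),\qquad \Pi_y(x)=K(x+y)-K(x-y)=4\arctan\frac{\sinh y}{\cosh x}.$$

**Theorem 1.2.** *There exist $u_c>0$ and pairwise disjoint open sets $\mathcal U_n\subset(0,\infty)$, $n\ge1$, independent of $\varepsilon$, with the following properties.*

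1. *For any compact $\mathcal K\subset\mathcal U_n$ there are $\varepsilon_0,c,C>0$ such that, if $\varepsilon<\varepsilon_0$ and $v/\varepsilon\in\mathcal K$, then $\phi_v$ escapes after $n$ bounces. Moreover, for all large $t$ there are $x_1(t)\ge c\varepsilon t$ and $x_2(t)$ with $|x_2-x_1-2\Lambda|\le C$ and*
$$\|\phi_v(t)-(-1)^n(\Pi_{x_1}+\Pi_{x_2})\|_{H^1}+\|\partial_t\phi_v(t)\|_{L^2}\le C\varepsilon.$$
2. *The set $\mathcal U_1$ contains all large numbers and is contained in $(u_c,\infty)$. For every $n\ge2$, infinitely many components of $\mathcal U_n$ accumulate at $u_c$ from the left.*
3. *There are sets $\Theta_n$, disjoint from all the $\mathcal U_k$, with $u_c\in\Theta_1$, such that every point of $\Theta_n$ is a limit both of points of $\Theta_{n+1}$ and of distinct components of $\mathcal U_{n+1}$.*

**Corollary 1.3.** *Let $n_1,\dots,n_k\ge2$ be any integers. There are open intervals $I_1<\dots<I_k$ in $(0,u_c)$ such that, for all small $\varepsilon$ and all $v\in\varepsilon I_j$, the pair $\phi_v$ escapes after $n_j$ bounces.*

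In particular, reflection and transmission alternate arbitrarily many times as the speed increases, provided that $\varepsilon$ is small enough.

**Remark 1.4.** For a fixed $\varepsilon$ we obtain finitely many windows, and their number tends to infinity as $\varepsilon\to0$. We do not describe the speeds outside the windows, and in particular we do not prove permanent capture. The $\phi^4$ and $\phi^6$ models are not covered.

**Remark 1.5.** The windows occur at speeds of order $1/\sinh R$. This may explain why they disappear from simulations with large $R$, as reported in [1]. The critical speeds listed in [8, Table 1] for $R=3.8,\,4.0,\,4.2$ correspond to $v\sinh R\approx0.18,\,0.17,\,0.16$. We do not use these data.

### 1.3. Notation

We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $\varepsilon$, and $f\asymp g$ if also $g\lesssim f$. Throughout, $v=\varepsilon u$ with $u$ in a compact subset of $(0,\infty)$, on which the constants may depend. The bracket $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\mathbb R)$. The energy density and the pressure are
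$$\mathsf e=\tfrac12(\phi_t^2+\phi_x^2)+U(\phi),\qquad \mathsf p=\tfrac12(\phi_t^2+\phi_x^2)-U(\phi).$$
They satisfy $\partial_t\mathsf e=\partial_x(\phi_t\phi_x)$ and $\partial_t(\phi_t\phi_x)=\partial_x\mathsf p$. Except in the Appendix, a dot denotes $d/dt$, and a prime on a time-dependent quantity denotes the derivative in the slow time $T$.

### 1.4. Organization of the manuscript

Section 2 introduces a reduced system for the subkinks and states three theorems from which Theorem 1.2 follows. Section 3 estimates the radiation before and during the collisions. Section 4 proves convergence to the reduced system, and Section 5 proves that kinks which start to escape never return. Section 6 constructs the windows of the reduced system, and Section 7 concludes. The Appendix proves that the reduced collision is inelastic at zero speed. Its proof is a comparison with explicit functions, which requires evaluating elementary functions at finitely many points.

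## 2. Preliminaries

### 2.1. The reduced system

For $q,p\in\mathbb R^2$ and $\sigma=\pm1$, let
$$r=q_2-q_1,\quad Q=q_1+q_2,\quad P=p_1+p_2,\quad V=\sigma e^{-r},\quad W=e^{-2q_1}=e^{r-Q}.$$
The Hamiltonian $\mathcal H=\frac12|p|^2+V+r-\frac12W$ gives the equations
$$q'=p,\qquad p_1'=1-V-W,\qquad p_2'=V-1.\tag{2.1}$$
Thus $P'=-W$ and $r''=2V-2+W$. This is a Toda lattice with indefinite signs, as in [13], with an additional constant force. We continue its orbits on the level $\mathcal H=h$ through two kinds of singularities.

At an *inner collision*, $q_1\to-\infty$ while $(q_2,p_2)$ converges. With $\zeta=\sigma e^{q_1}$ and $V=\zeta e^{-q_2}$, the equations become
$$\zeta'=\pm\sqrt{1+\zeta^2(2h-p_2^2-2V+2\log|V|)},\qquad q_2''=V-1.\tag{2.2}$$
At an *outer collision*, $\sigma=-1$ and $r\to-\infty$ while $(Q,P)$ converges. With $\zeta=\pm e^{r/2}$ and $W=\zeta^2e^{-Q}$, they become
$$\zeta'=\pm\sqrt{1+\zeta^2\left(h-\tfrac14P^2-\log\zeta^2+\tfrac12W\right)},\qquad Q''=-W.\tag{2.3}$$
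Both systems are $C^1$ near $\zeta=0$, and we let $\zeta$ cross zero. The resulting flow is reversible and depends continuously on the data.

We write $\sigma=\sigma_1\sigma_2$. An inner collision changes the sign $\sigma_1$, and an outer collision changes both signs. A *passage* is a sequence of three collisions: inner, outer, inner. It turns $(\sigma_1,\sigma_2)=(1,1)$ into $(-1,-1)$, and conversely.

An orbit is *outgoing* if eventually it has no collision, $\sigma=1$ and $q_1\to\infty$. Then $r$ is bounded and $P$ decreases to a limit $P_\infty\ge0$. The orbit is *escaping* if $P_\infty>0$, and *parabolic* if $P_\infty=0$. *Incoming* orbits are the time reversals of outgoing ones.

For $\sigma=1$, the system is smooth in the variables $(e^{-Q},P,r,r')$. For $u>0$ it has the equilibrium $(0,-2u,0,0)$, with eigenvalues $2u,0,\pm i\sqrt2$. Let $\gamma_u$ be the branch with $e^{-Q}>0$ of its unstable manifold, with initial signs $(1,1)$. It has energy $1+u^2$ and depends continuously on $u$. It is the only orbit with $e^{-Q}>0$ converging exponentially to this equilibrium as $T\to-\infty$. We define
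$$\mathcal U_n=\{u>0:\ \text{the collisions of $\gamma_u$ form exactly $n$ passages, and $\gamma_u$ is escaping}\}.$$

**Theorem 2.1.** *The sets $\mathcal U_n$ are open and satisfy items 2 and 3 of Theorem 1.2.*

### 2.2. Auxiliary estimates

For $0<x_1<x_2$, let $d_1=2x_1$, $d_2=x_2-x_1$ and $d=\min(d_1,d_2)$. Put
$$\Phi=\sigma_1\Pi_{x_1}+\sigma_2\Pi_{x_2},\qquad Z_j=\partial_{x_j}\Phi,\qquad L=-\partial_x^2+\cos\Phi.$$
By the implicit function theorem, an even state which is close to some $(\Phi,0)$ with $d$ large has a unique nearby decomposition
$$\phi=\Phi+g_0,\qquad \phi_t=v_1Z_1+v_2Z_2+g_1,\qquad \langle g_i,Z_j\rangle=0.\tag{2.4}$$
We set
$$\rho=v_1^2+v_2^2+e^{-d},\qquad \eta_0=\|(g_0,g_1)\|_{H^1\times L^2},\qquad \eta=\|(g_0,g_1)\|_{H^2\times H^1}.$$
The rescaled parameters are $q_1=x_1-\Lambda$, $q_2=x_2-3\Lambda$ and $p_j=v_j/\varepsilon$. The interaction energy is
$$E_{int}=64\sigma e^{-d_2}-32e^{-d_1}+16\varepsilon^2d_2=16\varepsilon^2\left(2\Lambda+V+r-\tfrac12W\right).$$

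**Lemma 2.2.** *Let $\rho,\eta_0,\varepsilon$ be small, and put $\mathcal R=\rho^{3/2}+\varepsilon^3$. Then*
$$c\eta_0^2-C\mathcal R\le E-32-16\varepsilon^2(2\Lambda+\mathcal H)\le C\eta_0^2+C\mathcal R.\tag{2.5}$$
*Along a solution of (1.1),*
$$|\dot x_j-v_j|\lesssim(|v_1|+|v_2|)\eta_0,\qquad |16\dot v_j+\partial_{x_j}E_{int}|\lesssim\eta_0^2+\eta_0\rho^{1/2}+\mathcal R.\tag{2.6}$$

*Proof.* This is the usual modulation analysis, as in [11, 12]. The exponential decay of $K'$ gives $\|\Phi''-\sin\Phi\|_{L^2}\lesssim e^{-3d/4}$ and
$$\|LZ_j\|_{L^2}+|\langle Z_i,Z_j\rangle-16\delta_{ij}|+|\langle\partial_{x_i}Z_i,Z_j\rangle|\lesssim e^{-d/2}.$$
The operator $-\partial_x^2+\cos K$ is nonnegative, and its kernel, spanned by $K'$, is isolated in the spectrum. Localization therefore gives $\langle Lg,g\rangle\gtrsim\|g\|_{H^1}^2$ for even $g$ orthogonal to $Z_1,Z_2$.

Near a subkink centered at $0$, a neighbor at distance $\delta$ adds a tail $\pm4e^{-\delta\pm x}$. Since $\int4e^x(1-\cos K)K'=32$ and $1-\cos\frac K2=1+\tanh x$, we obtain
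$$E(\Phi,0)=32+E_{int}+O(e^{-3d/2}+\varepsilon^2e^{-d/2}),$$
and the same expansion after one derivative in $x_j$. Taylor's formula and Young's inequality now give (2.5).

Differentiating $\langle g_0,Z_j\rangle=0$ gives the first bound in (2.6). Differentiating $\langle g_1,Z_j\rangle=0$ gives the second, because
$$\langle\phi_{tt},Z_j\rangle=-\partial_{x_j}E(\Phi,0)+O\big(\eta_0(e^{-d/2}+\varepsilon^2)+\eta_0^2\big).\qquad\square$$

For $\phi_v$ and $t$ near $-\infty$, we have $\sigma_1=\sigma_2=1$, $\eta=O(\varepsilon^2)$ and $|r|+|p_j+u|=O(\varepsilon)$. Hence
$$E(\phi_v)=32+16\varepsilon^2(2\Lambda+1+u^2)+O(\varepsilon^3).\tag{2.7}$$
If $\sigma=1$ and $q_1\ge0$, the term $\rho^{3/2}$ in (2.5) can be absorbed, and (2.7) gives
$$|p|+|r|\lesssim1,\qquad \eta_0\lesssim\varepsilon.\tag{2.8}$$
So, when $\sigma=1$, the decomposition and (2.8) persist as long as $q_1\ge0$.

In the next two theorems, $\varepsilon\to0$ and $v/\varepsilon\to u>0$ along a sequence.

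**Theorem 2.3.** *Suppose that $\gamma_u$ exists on $(-\infty,T_1]$ and that $T_1$ is not a collision time. There are times $t_*$ such that, for $T=\varepsilon(t-t_*)\le T_1$, the following holds.*

*The solution $\phi_v$ has the decomposition (2.4), with $\eta\lesssim\varepsilon^{9/8}$, outside one interval of $T$-length $O(\varepsilon^{1/4})$ near each collision time. Its signs are those of $\gamma_u$, and $(q,p)\to\gamma_u$ locally uniformly away from the collision times.*

*During an inner collision, $\phi_v(t,0)$ stays within $o(1)$ of the segment joining $0$ and $4\pi\sigma_2$. During an outer collision, $\phi_v(t,0)=o(1)$.*

**Theorem 2.4.** *If $\gamma_u$ is escaping, there are $c,T_0>0$ such that, for $\varepsilon$ small, (2.4) and (2.8) hold with $\sigma=1$ and $q_1\ge cT$ for all $T\ge T_0$.*

## 3. Energy Estimate Method

Near a collision, the energy does not separate the radiation from the kinetic energy of the subkinks. We use a second functional, which is the zero-frequency limit of the one used for breathers in [2]. With $s=\sin\frac\phi2$, let
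$$F=\int8(\phi_{xx}-\sin\phi)^2+12s^2\phi_x^2+24s^4-\tfrac12\phi_x^4+8\phi_{tx}^2+(8-4s^2-3\phi_x^2)\phi_t^2-\tfrac12\phi_t^4\,dx-\frac{1024}3.$$

**Lemma 3.1.** *The functional $F$ is conserved by the sine-Gordon flow in $H^2\times H^1$. Along (1.1), we have $\dot F=-2\varepsilon^2\mathcal B$, where*
$$\mathcal B=\Big\langle\frac{\delta F}{\delta\phi_t},s\Big\rangle=\int\phi_t\,\Xi-2s\phi_t^3,\qquad \Xi=-8\phi_{xx}\cos\tfrac\phi2-2s\phi_x^2+16s-8s^3.$$
*If $\rho$ and $\eta$ are small, then*
$$c\eta^2-C\rho^{3/2}\le F\le C\eta^2+C\rho^{3/2},\qquad |\mathcal B|\lesssim\eta^2+\rho.\tag{3.1}$$

*Proof.* Let $\partial_\pm=\partial_t\pm\partial_x$ and $a_\pm=\partial_\pm\phi$. Sine-Gordon solutions satisfy
$$\partial_\mp\big[(\partial_\pm a_\pm)^2-\tfrac14a_\pm^4\big]+\partial_\pm(a_\pm^2\cos\phi)=0.$$
Add the two conserved densities and twelve times the sine-Gordon energy density. An integration by parts gives $F+\frac{1024}3$. The formula for $\dot F$ follows, since (1.1) adds $-2\varepsilon^2s$ to $\phi_{tt}$.

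Cut the line into four cells at the midpoints between consecutive subkinks. On each cell choose $\varsigma=\pm s$ so that its subkink solves $\phi_x=2\varsigma$, and put $k=\phi_x-2\varsigma$. Expanding in $k$ gives the identity
$$F=8\|\phi_{xx}-\sin\phi\|_{L^2}^2+8\int(\phi_{tx}^2+\phi_t^2\cos\phi)-\int\Big[4\varsigma k^3+\tfrac12k^4+3k(4\varsigma+k)\phi_t^2+\tfrac12\phi_t^4\Big]+\mathcal G,\tag{3.2}$$
where $\mathcal G=\int32\varsigma^3\phi_x-\frac{1024}3$. The quantity $\mathcal G$ depends only on the values of $\phi$ at the three midpoints. It vanishes to fourth order at the nearby multiples of $2\pi$.

The distance of these values to $2\pi\mathbb Z$, and the $L^2$ and $L^\infty$ norms of $k$ and $\phi_t$, are $O(\eta+\rho^{1/2})$. Therefore
$$F=8\|Lg_0+O_{L^2}(\eta^2+e^{-3d/4})\|_{L^2}^2+8\langle Lg_1,g_1\rangle+O(\eta^3+\rho^{3/2}).$$
The coercivity of $L$ gives the bounds on $F$. Finally, $\Xi$ vanishes on each subkink, so $\|\Xi\|_{L^2}\lesssim\eta+e^{-d/2}$. This gives the bound on $\mathcal B$. $\square$

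The next lemma follows $\phi_v$ from $t=-\infty$, uniformly in $\varepsilon$.

**Lemma 3.2.** *There is $z_0>0$ such that, for small $\varepsilon$, the parameter $z=q_1$ of $\phi_v$ decreases from $+\infty$ to $z_0$. During this time,*
$$|p_j+u|\lesssim e^{-z/4}+\varepsilon,\qquad |F|\lesssim\varepsilon^3\Lambda.$$

*Proof.* The bounds (2.8) hold while $z\ge z_0$. Let $\chi$ be smooth and odd, with $|\chi|\le1$ and $\chi=1$ on $[\frac12,\infty)$. Define
$$\mathcal M=E-v\int\chi(x/z)\phi_t\phi_x\,dx-\frac{2M}\gamma,\qquad \mathcal N=|\mathcal M|+\varepsilon^2e^{-z/2}.$$
By Definition 1.1, $\mathcal M\to0$ exponentially as $t\to-\infty$.

**Step 1.** (Coercivity.) Let $\omega(\phi)=4\sin\frac\phi4\,(\cos^2\frac\phi4+\varepsilon^2)^{1/2}$, so that $\omega^2=2U$ and $M=\int_0^{4\pi}\omega$. Put
$$\psi=4\pi-\phi,\qquad b=\phi_x/\gamma+\omega(\phi).$$
Completing the squares, with norms taken in $L^2(0,\infty)$, we get
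$$\mathcal M\ge\|\phi_t-v\chi\phi_x\|^2+\|b\|^2-(1+o(1))\psi(t,0)^2.$$
On $[0,z]$ we have $|\psi|\lesssim\varepsilon$, and so $\psi_x=(1+O(\varepsilon^2))\psi-\gamma b$. Integrating backward from $x=z$ gives
$$|\psi(x)|\le\gamma\int_x^ze^{-0.9(y-x)}|b(y)|\,dy+C\varepsilon e^{-0.9(z-x)}.$$
In particular $\psi(t,0)^2\le0.6\|b\|^2+C\varepsilon^2e^{-1.8z}$. It follows that
$$\|\phi_t-v\phi_x\|^2+\|b\|^2+\psi(t,0)^2+\int_0^{z/2}\mathsf e\,dx\lesssim\mathcal N.\tag{3.3}$$
Projecting on $Z_j$ and using (2.6), we obtain $|v_j+v|+|\dot z+v|\lesssim\mathcal N^{1/2}+\varepsilon^2$.

**Step 2.** (Estimate of $\mathcal M$.) The local conservation of momentum and (3.3) give $|\dot{\mathcal M}|\lesssim v\mathcal N/z$. While $\dot z\le-v/2$, this implies
$$|d\mathcal M/dz|\le Cz^{-1}(|\mathcal M|+\varepsilon^2e^{-z/2}).$$
Gronwall's lemma from $z=\infty$ gives $\mathcal N\lesssim\varepsilon^2e^{-z/2}$. If $z_0$ is large, this improves the assumption on $\dot z$. It also proves the bound on $p_j$.

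**Step 3.** (Estimate of $F$.) Assume $\eta\le\varepsilon$, which is true near $t=-\infty$. By (3.3), replacing $\phi_t$ by $v\phi_x$ on $x>0$ changes $\mathcal B$ by $O(\mathcal N^{1/2})$. Integration by parts and (3.3) give
$$\int_0^\infty\phi_x\Xi=-4\int_0^\infty s\phi_x^3+O(\mathcal N),\qquad \int_0^\infty s\phi_x^3=\gamma^2\int_0^\infty s\omega^2\phi_x+O(\mathcal N^{1/2})=O(\mathcal N^{1/2}).$$
Here we used that $s$, $s^3$ and $s\omega^2$ have zero integral over $0\le\phi\le4\pi$. Together with (3.1), this gives $|\mathcal B|\lesssim\min(\varepsilon^2,\varepsilon e^{-z/4})$.

Since $F=O(\varepsilon^3)$ near $t=-\infty$, integration gives $|F|\lesssim\varepsilon^3\Lambda$. Then (3.1) improves the assumption on $\eta$. $\square$

We now cross a collision. Its fast variables $(y,\nu)$ and slow variables $(X,Y)$ are as follows.

| Collision | $y$ | $\nu$ | $X$ | $Y$ | $X_*$ | $\bar x$ |
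|---|---|---|---|---|---|---|
| inner | $x_1$ | $v_1$ | $x_2$ | $v_2$ | $3\Lambda$ | $2\Lambda$ |
| outer ($\sigma=-1$) | $\frac{x_2-x_1}2$ | $\frac{v_2-v_1}2$ | $\frac{x_1+x_2}2$ | $\frac{v_1+v_2}2$ | $2\Lambda$ | $0$ |

**Lemma 3.3.** *Suppose that at a time $t_0$ the solution $\phi_v$ satisfies*
$$e^{-2y}=\varepsilon^{3/2},\quad 0<-\nu\lesssim\varepsilon^{3/4},\quad |X-X_*|\lesssim1,\quad |Y|+\eta\lesssim\varepsilon.$$
*Then at a time $t_1=t_0+O(\varepsilon^{-3/4})$ we have again $e^{-2y}=\varepsilon^{3/2}$ and $\eta\lesssim\varepsilon$, now with $0<\nu\lesssim\varepsilon^{3/4}$. The signs have changed as in Section 2.1. The increments over $[t_0,t_1]$ satisfy*
$$|\Delta X|\lesssim\varepsilon^{1/4},\qquad |\Delta Y|\lesssim\varepsilon^{5/4},\qquad |\Delta F|\lesssim\varepsilon^{9/4}.$$
*On $[t_0,t_1]$, the value $\phi_v(t,0)$ behaves as stated in Theorem 2.3.*

*Proof.* **Step 1.** (Reference states.) The function $S(\tau,x)=4\arctan(\tau\operatorname{sech}x)$ solves the sine-Gordon equation. As observed in [14], it is an exact sum of a kink and an antikink:
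$$\vec S(\tau):=(S,S_\tau)=\Big(\pm\Pi_y,\frac{\partial_y\Pi_y}{\cosh y}\Big)\quad\text{for }\tau=\pm\sinh y.$$
The state $\vec S(0)=(0,4\operatorname{sech}x)$ is a critical point of $F$. Indeed, $F$ is even in $\phi$, and $f=4\operatorname{sech}x$ solves $-16f''+16f-2f^3=0$. The integral defining $F$ equals $512/3$ at this state.

The sine-Gordon flow is a diffeomorphism preserving $F$, so every $\vec S(\tau)$ is a critical point with the same value. By the computation (3.2), a static subkink is also critical, and it contributes $256/3$.

With the signs taken at $t_0$, define in the inner and outer cases respectively
$$\mathcal S(\tau,X)=(\sigma_2\Pi_X,0)-\sigma_1\vec S(\tau),\qquad \mathcal S(\tau,X)=-\sigma_2\big[\vec S(\tau,\cdot-X)+\vec S(\tau,\cdot+X)\big].$$
We take $|\tau|\le\sinh y(t_0)$ and $|X-X(t_0)|\le1$. The pieces of $\mathcal S$ are then at distance at least $\frac94\Lambda-C$ from each other. Hence $F(\mathcal S)$, $DF(\mathcal S)$ and $E_0(\mathcal S)-32$ are $O(\varepsilon^2)$, where $E_0$ is the sine-Gordon energy.

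For $|\tau|=\sinh y$, the state $\mathcal S$ has the form (2.4) with $g_0=g_1=0$, $Y=0$ and $\nu=\nu_*:=\operatorname{sgn}\tau/\cosh y$. The change of sign of $\tau$ produces the required change of $\sigma_1,\sigma_2$.

Fix a large $y_0$. While $y\ge y_0$, we take $X$ and $\tau=\mp\sinh y$ from the decomposition of $\phi_v$. In the remaining bounded time interval, we freeze $X$ and let $\dot\tau=1$. Let $\mu$ be the distance in $H^2\times H^1$ between the solution and $\mathcal S(\tau,X)$. For $y\ge y_0$,
$$\mu\asymp\eta+|\nu-\nu_*|+|Y|.$$
At $t_0$, (2.5) and (2.7) give $\nu^2-\nu_*^2=O(\varepsilon^2\Lambda)$. So $\mu(t_0)\lesssim\varepsilon$, and also $|F(t_0)|\lesssim\varepsilon^2$ by (3.1).

**Step 2.** (Estimates for $y\ge y_0$.) Assume $\mu\le\varepsilon^{0.9}$. Since $|\nu_*|\gtrsim\varepsilon^{3/4}$, (2.6) gives $\dot\tau=1+o(1)$ and $|\dot X|\lesssim\mu$. Thus the elapsed time is $O(\varepsilon^{-3/4})$, and $X$ changes by $o(1)$.

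Put $\mathcal P=-\int_{\bar x}^\infty\phi_t\phi_x\,dx$. The tails of $\mathcal S$ at $\bar x$ are $O(\varepsilon)$, and $DF(\mathcal S)=O(\varepsilon^2)$. Therefore, for all values of $\tau$,
$$|\dot{\mathcal P}|=|\mathsf p(t,\bar x)|\lesssim\mu^2+\varepsilon^2,\qquad |\dot F|\lesssim\varepsilon^2(\mu+\varepsilon^2).\tag{3.4}$$
Using the orthogonality conditions, we also have
$$\mathcal P=c_0Y+O(|\nu_*|\mu+\mu^2+\varepsilon^2),\tag{3.5}$$
with $c_0=8$ in the inner case and $c_0=16$ in the outer case. So $|F|\lesssim\varepsilon^2$ and $|\mathcal P|\lesssim\varepsilon$ persist, and
$$|Y|\lesssim\varepsilon+|\nu_*|\mu.$$

Next, (2.7) gives $E_0(\phi)=32+O(\varepsilon^2\Lambda)$. We expand $E_0$ at $\mathcal S$, using $\|\Phi''-\sin\Phi\|_{L^2}\lesssim|\nu_*|^{3/2}$. This gives
$$|\nu_*||\nu-\nu_*|\lesssim\varepsilon^2\Lambda+|\nu_*|^{3/2}\mu+\mu^2,\qquad\text{hence}\qquad|\nu-\nu_*|\lesssim\varepsilon+|\nu_*|^{1/2}\mu.$$

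Finally, by (3.2), the quadratic part of $F$ at $\mathcal S$ is
$$(f_0,f_1)\mapsto8\|Lf_0\|_{L^2}^2+8\langle Lf_1,f_1\rangle,$$
up to a form of norm $O(|\nu_*|)$. Expanding $F$ at $\mathcal S$ therefore gives $\eta^2\lesssim\varepsilon^2+(|\nu_*|+\mu)\mu^2$.

For $y_0$ large, these three bounds imply $\mu\lesssim\varepsilon$, which improves our assumption.

**Step 3.** (Conclusion.) Step 2 brings the solution to $y=y_0$ with $\mu\lesssim\varepsilon$. With $X$ frozen, $\mathcal S$ solves (1.1) up to an error $O(\varepsilon^2)$ in $H^1$. Gronwall's lemma preserves $\mu\lesssim\varepsilon$ on the bounded interval until $\tau=\sinh(y_0+1)$. Then Step 2 applies again until $y=y(t_0)$.

Inserting $\mu\lesssim\varepsilon$ in (3.4), (3.5) and $|\dot X|\lesssim\mu$ gives the increments. The statement on $\phi_v(t,0)$ follows from the formulas for $\mathcal S$. $\square$

## 4. Proof of Theorem 2.3

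Let $t_*$ be the time at which $q_1=z_0$ in Lemma 3.2.

**Step 1.** (Approximate equations.) As long as $\rho\lesssim\varepsilon^{3/2}$ and $|F|\lesssim\varepsilon^{9/4}$, (3.1) gives $\eta\lesssim\varepsilon^{9/8}$. Lemma 2.2 and (2.7) then yield
$$\begin{gathered}q'=p+O(\varepsilon^{9/8}|p|),\qquad \mathcal H=1+u^2+o(1),\\ p'=-\nabla_q\mathcal H+O\big(\varepsilon^{1/8}(1+|p|+|V|^{1/2}+W^{1/2})\big).\end{gathered}\tag{4.1}$$
Moreover $|\dot F|\lesssim\varepsilon^{7/2}$, so $F$ changes by $O(\varepsilon^{5/2})$ on a bounded interval of $T$. Each application of Lemma 3.3 changes $F$ by $O(\varepsilon^{9/4})$. Since there are finitely many collisions before $T_1$, the bound on $F$ closes.

**Step 2.** (The incoming orbit.) By (2.8), (4.1) and Lemma 3.2, a subsequence of $(q,p)$ converges locally uniformly on $T\le0$ to a solution of (2.1). The limit satisfies $|p_j+u|\lesssim e^{-q_1/4}$. So $r$ converges exponentially as $T\to-\infty$, and the equation for $r''$ shows that its limit is $0$.

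The limit orbit is therefore $\gamma_u$, normalized by $q_1(0)=z_0$, and the whole sequence converges. By (4.1), convergence continues on compact intervals without collisions.

**Step 3.** (Collisions.) Near a collision of $\gamma_u$, we use the coordinates of (2.2) or (2.3). In a small fixed neighborhood, $|p|+|V|^{1/2}+W^{1/2}\lesssim1/|\zeta|$. The condition $e^{-d}\le\varepsilon^{3/2}$ reads $|\zeta|\ge\varepsilon^{1/4}/2$.

In this region, (4.1) shows that the equation for $\zeta'$ holds up to $o(1)$, and in particular $|\zeta'|\ge\frac12$. The equation for the slow momentum holds up to $O(\varepsilon^{1/8}/|\zeta|)$, whose time integral is $O(\varepsilon^{1/8}\Lambda)$.

When $|\zeta|$ reaches $\varepsilon^{1/4}/2$, Lemma 3.3 applies. In a time $\Delta T=O(\varepsilon^{1/4})$, it changes the sign of $\zeta$ and moves the slow coordinates by $O(\varepsilon^{1/4})$.

Thus the integral form of (2.2) or (2.3) holds with an error $o(1)$. These systems are Lipschitz, so convergence continues beyond the collision. Induction on the number of collisions concludes the proof. $\square$

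## 5. Proof of Theorem 2.4

For odd solutions, the momentum on a half-line is monotone, and this is the basis of the stability argument in [17]. Our solution is even, and the pressure at the origin has no sign. We instead measure the pressure at a point where the energy density is small, selected by a maximum principle.

Write $z=q_1$, and let $I(t)$ be a primitive of $-\int_0^\infty\phi_t\phi_x\,dx$. Under (2.8), we have $\dot I=8(\dot x_1+\dot x_2)+O(\varepsilon^2)$. So the increments satisfy
$$\Delta I=16\Delta z+O(1+\varepsilon\Delta T).\tag{5.1}$$

**Lemma 5.1.** *Fix $a>0$ and let $N$ be large. Suppose that (2.8) holds, with $\sigma=1$ and $z\ge N$, on an interval of $T$-length at most $aN$. Then, on this interval, $I$ differs from a convex function by at most $C_aN^{3/4}$.*

*Proof.* Let $\psi=\phi-4\pi\sigma_1$. On $|x|\le N$ we have $\mathsf e\asymp\psi_t^2+\psi_x^2+\psi^2$, and $\int_{-N}^N\mathsf e\lesssim\varepsilon^2$. Since $U$ is even about the vacuum, (1.1) gives
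$$\mathsf p=\psi_x^2+\tfrac14(\partial_t^2-\partial_x^2)\psi^2+O(\psi^4).$$
The function $A(t,y)=I(t)+\int_0^y(y-x)\mathsf e(t,x)\,dx$ satisfies $A_{yy}=\mathsf e$ and $A_{tt}=\mathsf p$.

Let $\ell=N^{1/4}$ and $\kappa=\varepsilon^2N^{-3/4}$, and let $\vartheta\ge0$ be a standard mollifier supported in $[-\ell,\ell]$. Define
$$B=\vartheta*\left(A-\tfrac14\psi^2\right),\qquad \bar I(t)=\max_{|y|\le N/2}\big(B(t,y)-\kappa y^2\big).$$
Since $|B-I|\lesssim\varepsilon^2(|y|+\ell)$, any maximizer $y_*$ is $O(N^{3/4})$, and $|\bar I-I|\lesssim N^{3/4}$.

The second difference of $B$ at $y_*$, with step $4\ell$, is at most $32\kappa\ell^2$. Hence
$$2\ell\int_{|x-y_*|\le\ell}\mathsf e\,dx\le32\kappa\ell^2+C\varepsilon^2/\ell.$$
So the energy in $|x-y_*|\le\ell$ is $O(\varepsilon^2N^{-1/2})$. Consequently, at $y_*$,
$$B_{tt}=\vartheta*\big(\psi_x^2+O(\psi^4)\big)-\tfrac14\vartheta''*\psi^2\ge-C\varepsilon^2N^{-5/4}.$$

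At every time, the continuous function $\bar I(t)+C\varepsilon^2N^{-5/4}(t-t_0)^2$ is therefore touched from below by a $C^2$ function with positive second derivative. It is thus convex. With $t_0$ in the interval, the added term is $O(a^2N^{3/4})$. $\square$

*Proof of Theorem 2.4.* Let $c=P_\infty/8$, so that $q_1/T\to4c$ along $\gamma_u$. Fix a large $T_0$, put $T_j=2^jT_0$, and normalize $I$ by $I=16z$ at $T_0$. Let $s_j$ be the slope of the chord of $I/16$ over $[T_j,T_{j+1}]$, as a function of $T$.

By Theorem 2.3 and (5.1), for small $\varepsilon$ we have $z\ge3cT$ on $[T_0,2T_0]$ and $s_0\ge3c$. As long as $z\ge cT$, Lemma 5.1 with $N=cT_j$ gives
$$\tfrac1{16}\big(I(T)-I(T_{j+1})\big)\ge s_j(T-T_{j+1})-CT_j^{3/4},\qquad T_{j+1}\le T\le T_{j+2},$$
with $C$ independent of $T_0$.

In particular $s_{j+1}\ge s_j-CT_j^{-1/4}$. For $T_0$ large, all the slopes are thus at least $\frac52c$, and $I/16\ge2cT$. By (5.1), $z\ge\frac32cT$. A continuity argument shows that this holds for all $T\ge T_0$. $\square$

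## 6. Proof of Theorem 2.1

When $\sigma=1$, the internal energy $J=\frac14r'^2+e^{-r}+r\ge1$ satisfies
$$h=\tfrac14P^2+J-\tfrac12W,\qquad J'=\tfrac12Wr',\qquad |(\sqrt{J-1})'|\le\tfrac12W.\tag{6.1}$$

### 6.1. Large speeds

**Lemma 6.1.** *All large $u$ belong to $\mathcal U_1$.*

*Proof.* Use the time $uT$ and the variables $\hat p=p/u$, $\hat V=V/u^2$, $\hat W=W/u^2$. The equations become
$$\hat p_1'=u^{-2}-\hat V-\hat W,\quad \hat p_2'=\hat V-u^{-2},\quad \hat W'=-2\hat p_1\hat W,\quad \hat V'=(\hat p_1-\hat p_2)\hat V.$$
Before the first collision, (6.1) gives $|r'|\le\int_{-\infty}^TW$, hence $p_1\le-u$ and $|r|\le\hat W/4$. Thus, for a small fixed $\delta$, the orbit reaches $\hat W=\delta$ with $V\asymp1$.

For $u=\infty$, the points with $\hat V=\hat W=0$ are equilibria. The invariant sets $\hat V=0$ and $\hat W=0$ contain the chain of connections
$$\hat p=(-1,-1)\xrightarrow{\ \text{inner}\ }(1,-1)\xrightarrow{\ \text{outer}\ }(-1,1)\xrightarrow{\ \text{inner}\ }(1,1).$$
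Along each connection, the rescaled equations (2.2) and (2.3) converge as $u\to\infty$. This holds as long as the inactive quantity among $|\hat V|,\hat W$ enters with size $o(1)$ and at least $u^{-C}$, since the logarithms carry a factor $u^{-2}$. That quantity leaves the connection with a comparable size.

Near each of the two intermediate equilibria, it grows exponentially up to $\delta$, while the other quantity decays exponentially from $\delta$. The time spent there tends to infinity and is $O(\log u)$. So $\hat p$ changes by $O(\delta)$, and the decaying quantity leaves with size $o(1)$ and at least $u^{-C}$.

The orbit therefore makes one passage and reaches $\hat W=\delta$ with $\hat p=(1,1)+O(\delta)$ and $J\lesssim\delta^2u^2$. Afterwards, as long as $p_1\ge u/2$, we have $\int W\,dT\le\delta u$. By (6.1), $p_1=\frac12(P-r')$ stays equal to $u(1+O(\delta))$. Hence the orbit is escaping. $\square$

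### 6.2. Orbits far from the collisions

Restrict $h$ to a large bounded interval $[1,h_1]$. For $Q_0$ large, let
$$\Omega=\{\sigma=1,\ W\le1,\ Q\ge Q_0\},\qquad \Sigma^\pm=\Omega\cap\{Q=Q_0,\ \pm P>0\}.$$
In $\Omega$, the variables $r$ and $p$ are bounded, and $P\,dP/dQ=-W\asymp-e^{-Q}$. An orbit starting on $\Sigma^+$ is either outgoing or *returns* transversally through $\Sigma^-$. It escapes if $P^2>Ce^{-Q}$ with $P>0$ at some time. It returns if $P^2<ce^{-Q}$ at some time.

Thus escaping and returning are open conditions, and the sets $\mathcal U_n$ are open. The set $\mathcal D^-\subset\Sigma^-$ of points on incoming orbits is compact.

Let $\theta$ be the clockwise polar angle of $(r,r')$. The next lemma is in the spirit of the analysis of parabolic orbits in [16].

**Lemma 6.2.** *Let $h$ vary in a compact subset of $(1,h_1]$, and let $Q_0$ be large. For every $(\theta,h)$ there is exactly one parabolic point of $\Sigma^+$, and it depends continuously on $(\theta,h)$. Nearby points with the same $(\theta,h)$ escape if they have a larger $P$, and return if they have a smaller $P$.*

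*Proof.* Fix a small $P_0$. For $Q_0$ large, all points with $P\ge P_0$ escape. In $\Omega\cap\{|P|\le P_0\}$, the quantity $J-1$ is bounded below, $\theta'\asymp1$, and $(\theta,Q,P,h)$ are coordinates. The equations become
$$\frac{dQ}{d\theta}=P\alpha_1,\qquad \frac{dP}{d\theta}=-e^{-Q}\alpha_2,$$
where $\alpha_1,\alpha_2$ are smooth positive functions of $(\theta,P,e^{-Q},h)$.

If $P_0$ and $e^{-Q_0}$ are small, the first right-hand side increases with $P$, and the second increases with $Q$. The $P$-derivative of the second is $O(e^{-Q})$.

Consider an outgoing solution, and a second solution with the same initial $\theta,Q$ and a larger $P$. The differences of the $Q$'s and of the $P$'s stay nonnegative. Since $\int e^{-Q}d\theta<\infty$ along the first solution, the difference of the $P$'s stays bounded away from zero. So the second solution escapes.

Small values of $P$ return, and both alternatives are open. Hence there is exactly one parabolic value. Its graph is closed, which gives the continuity. $\square$

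### 6.3. A single passage

Outer collisions are parametrized by $(Q,P,h)$, and time reversal acts on them by $\iota(Q,P,h)=(Q,-P,h)$. If the first two collisions of the orbit of $\xi\in\Sigma^-$ are inner and outer, let $\pi(\xi)$ be the second one. The map $\pi$ has an open domain. It is injective, and it is a local homeomorphism on each energy level.

**Lemma 6.3.** *Let $\mathcal K\subset\Sigma^-$ be compact. Then $P\circ\pi$ is bounded above on $\mathcal K\cap\operatorname{dom}\pi$. For any $C$, the set $\{\xi\in\mathcal K\cap\operatorname{dom}\pi:P(\pi(\xi))\ge-C\}$ is compact.*

*Proof.* We first show that every orbit from $\Sigma^-$ reaches an inner collision. Consider its maximal interval of existence for (2.1), on which $P<0$ decreases. Suppose that $P$ is bounded, so that $\int W<\infty$. If the interval is finite, (6.1) bounds the solution, which is impossible. If it is infinite, then $W(1+W)\gtrsim WV=e^{-Q}\to\infty$, which is also impossible.

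So $P\to-\infty$. Since $-P'=W\ge\frac12P^2-2h$, this happens in finite time, and $W\to\infty$. Then $(\log V)''=2-2V-W$ is eventually negative. Hence $V$ is bounded and $(q_2,p_2)$ converges, as claimed.

By compactness, a fixed short time after this collision no other collision has occurred, and $P$ is uniformly bounded. Since $P$ decreases afterwards, $P\circ\pi$ is bounded above.

Now let $\xi_k\to\xi$ with $P(\pi(\xi_k))\ge-C$. After the first collision, the orbit of $\xi$ has $\sigma=-1$ and $P\ge-C$ on its maximal regular interval. So $W$ is integrable up to the end of this interval, and $r''=-2e^{-r}-2+W$ bounds $r'$ from above.

If the interval were infinite, we would have $r\to-\infty$ at least linearly. Then $\zeta\to0$ and $|\zeta'|\to1$ in (2.3), which is absurd. So the interval is finite, $(Q,P)$ converges, and necessarily $r\to-\infty$. This is an outer collision, so $\xi\in\operatorname{dom}\pi$. $\square$

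Define
$$\mathcal C^-=\pi(\mathcal D^-\cap\operatorname{dom}\pi),\qquad \mathcal C^+=\iota\,\mathcal C^-,\qquad \mathcal A=\pi^{-1}(\mathcal C^+).$$
The sets $\mathcal C^\pm$ do not depend on $Q_0$. The set $\mathcal A$ consists of the points of $\Sigma^-$ whose orbits make one passage and are then outgoing. By Lemma 6.3, the sets $\mathcal C^\pm$ are closed, $\mathcal C^-\cap\mathcal C^+$ is compact, and $\mathcal A$ is closed in $\Sigma^-$.

Let $u_c$ be the infimum of the $u>0$ for which $\gamma_u$ makes exactly one passage and is then outgoing. It is finite by Lemma 6.1.

If $u_c=0$, compactness gives a point of $\mathcal C^-\cap\mathcal C^+$ with $h=1$. By Lemma A.1 and time reversal, this point has both $P>0$ and $P<0$. Hence $u_c>0$. The infimum is attained because $\mathcal A$ is closed, and $\gamma_{u_c}$ is parabolic because escaping is an open condition.

Put $h_c=1+u_c^2$, and choose $Q_0$ so that Lemma 6.2 holds near $h_c$. Let $\Gamma_h\subset\Sigma^-$ be the circle of points of energy $h$ which are parabolic backward in time.

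**Lemma 6.4.** *The circle $\Gamma_{h_c}$ contains a point whose orbit makes one passage and escapes. It also contains a point outside $\mathcal A$.*

*Proof.* The time reversal of $\gamma_{u_c}$ provides the first point.

Suppose that $\Gamma_{h_c}\subset\mathcal A$, and work in the plane of outer collisions with energy $h_c$. Then $\Gamma=\pi(\Gamma_{h_c})$ is a Jordan curve contained in $\mathcal C^+$. By Lemma 6.2, $\Gamma$ is the boundary of $\mathcal C^-$, and $\mathcal C^-$ has nonempty interior. So $\mathcal C^-$ is the closure of one component of the complement of $\Gamma$.

It cannot be the unbounded component, because $\mathcal C^-\cap\iota\,\mathcal C^-$ is compact. So $\mathcal C^\pm$ are closed Jordan domains. The inclusion $\Gamma\subset\mathcal C^+$ then gives $\mathcal C^-\subset\mathcal C^+$, and by symmetry $\Gamma=\iota\Gamma$. But the outer collision of $\gamma_{u_c}$ belongs to $\iota\Gamma$ and not to $\Gamma$. This is a contradiction. $\square$

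### 6.4. Construction of the windows

Let $\theta_1,\theta_2$ be the angles of the two points in Lemma 6.4. Both of their properties are open. So there is $\delta>0$ such that they hold at the same angles on $\Gamma_{1+u^2}$ whenever $|u-u_c|<\delta$.

Let $\Theta_n$ be the set of $u_*\in(u_c-\delta,u_c+\delta)$ with the following two properties:

- the collisions of $\gamma_{u_*}$ form exactly $n$ passages, and $\gamma_{u_*}$ is parabolic;
- for all $u$ close to $u_*$ on one side of it, $\gamma_u$ returns to $\Sigma^-$ after its $n$-th passage.

By minimality, $u_c\in\Theta_1$, and the relevant side is the left one. Clearly $\Theta_n$ meets no $\mathcal U_k$.

Take $u_*\in\Theta_n$, and let $\xi(u)\in\Sigma^-$ be the return point, which is continuous in $u$. As $u\to u_*$, the time spent in $\Omega$ before this return tends to infinity. Any limit point of $\xi(u)$ can therefore neither return nor escape backward in time, so it lies on $\Gamma_{1+u_*^2}$. Since $\theta'\asymp1$ during the excursion, the continuous lift of the angle of $\xi(u)$ tends to infinity.

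Hence there are two interlaced sequences $a_j,b_j\to u_*$ for which $\xi$ has the angles $\theta_1$ and $\theta_2$ respectively. For large $j$, we get $a_j\in\mathcal U_{n+1}$ and $\xi(b_j)\notin\mathcal A$. So the $a_j$ lie in distinct components of $\mathcal U_{n+1}$, and these components converge to $u_*$.

Let $\bar u_j$ be an endpoint of the component of the open set $\{u:\xi(u)\notin\mathcal A\}$ which contains $b_j$. Then $\xi(\bar u_j)\in\mathcal A$, and $\gamma_{\bar u_j}$ is parabolic because escaping is open. For $u$ in that component and near $\bar u_j$, the orbit makes $n+1$ passages, crosses $\Sigma^+$, and must return. Therefore $\bar u_j\in\Theta_{n+1}$, and $\bar u_j\to u_*$.

This proves item 3. By induction, every $\Theta_n$ with $n\ge2$ accumulates at $u_c$ from the left. Item 2 follows from this, Lemma 6.1 and the definition of $u_c$. $\square$

## 7. Proof of Theorem 1.2

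Items 2 and 3 are Theorem 2.1. By compactness, it suffices to prove item 1 along a sequence $\varepsilon\to0$ with $v/\varepsilon\to u\in\mathcal U_n$.

Up to the time $T_0$ of Theorem 2.4, we apply Theorem 2.3. Away from the collisions, $\phi_v(t,0)=2\pi(\sigma_1+\sigma_2)+o(1)$. In one passage this value goes from $\pm4\pi$ through $0$ to $\mp4\pi$. By the last part of Theorem 2.3, it crosses $[-3\pi,3\pi]$ exactly once while doing so.

After $n$ passages, $\sigma_1=\sigma_2=(-1)^n$. Theorem 2.4 and (2.8) then give the asserted description for all later times, and they exclude any further crossing. $\square$

For Corollary 1.3, use item 2 to choose successively relatively compact intervals $I_j\subset\mathcal U_{n_j}$, each closer to $u_c$ than the previous one. Then apply item 1.

## Appendix A. The collision at zero speed

In this appendix a dot denotes $d/dT$, and a prime denotes the derivative of a function of one variable.

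**Lemma A.1.** *Consider an incoming orbit with $h=1$ whose first two collisions are inner and outer. Then $P>0$ at the outer collision.*

*Proof.* Define
$$x=-p_2,\qquad G=x^2+V-1,\qquad D=1-V=x^2-G,\qquad w=\dot G=PV+2x.$$
From (2.1) and $h=1$, we obtain
$$\dot x=D,\qquad \dot w=S-2VG,\qquad S=2(1-V+V\log|V|).\tag{A.1}$$
These equations remain valid across the inner collision. At the outer collision, $x\to+\infty$. For $0<D<1$, put
$$f(D)=\frac SD=\sum_{n\ge1}\frac{2D^n}{n(n+1)}.$$

**Step 1.** (The range $x\le0.2$.) As $T\to-\infty$, (6.1) shows that $P$ and $J-1$ tend to $0$, and that $\sqrt{J-1}\le|P|/2$. Thus $\frac12P^2\le W\le P^2$. Hence $|P|\asymp|T|^{-1}$, $W\asymp T^{-2}$ and $|\dot W|\lesssim|T|^{-3}$. Also
$$J-1=\tfrac12Wr-\tfrac12\int_{-\infty}^T\dot Wr=O(|T|^{-3}).$$
It follows that $x\asymp|T|^{-1}$, that $|D|+|G|\lesssim|T|^{-3/2}$, and that $w\to0$.

The quantity $\mathcal E_0=(w^2+2G^2)^{1/2}$ satisfies $|\dot{\mathcal E}_0|\le|S+2DG|$. Integrating gives $\mathcal E_0=O(T^{-2})$, so $D=O(T^{-2})$. Integrating again gives $\mathcal E_0=O(x^3)$. In particular $D>0$ near $T=-\infty$, and we can use $x$ as the variable:
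$$G'=w/D,\qquad w'=f(D)+2G-2G/D,\qquad \mathcal E_0'\le f(D)+2|G|.$$
This gives $\mathcal E_0<0.4x^3$ for small $x$. While this bound holds and $x\le0.2$, we have $|G|\le0.057x^2$ and $f(D)+2|G|\le1.19x^2$. So it holds up to $x=0.2$.

**Step 2.** (The range $0.2\le x\le1$.) Let $\bar G=0.118x^3$ and $\bar w=0.325x^4$, and put
$$\mathcal E=\big((w-\bar w)^2+2(G-\bar G)^2\big)^{1/2}.$$
Step 1 gives $\mathcal E(0.2)\le0.0047$. We have
$$(w-\bar w)'=-\frac{2(G-\bar G)}D+R_1,\qquad (G-\bar G)'=\frac{w-\bar w}D+R_2,$$
where
$$R_1=f(D)+2G-\frac{2\bar G}D-\bar w',\qquad R_2=\frac{\bar w}D-\bar G'.$$

At $G=\bar G$, with $\bar D=x^2-\bar G$, these functions are
$$\bar R_1=f(\bar D)-\frac{0.236x}{1-0.118x}-1.064x^3,\qquad \bar R_2=x^2\Big(\frac{0.325}{1-0.118x}-0.354\Big).$$
The rounded values of $\bar R_1$ are as follows.

| $x$ | 0.2 | 0.3 | 0.4 | 0.5 | 0.6 | 0.7 | 0.8 | 0.9 | 1 |
|---|---|---|---|---|---|---|---|---|---|
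| $10^3\bar R_1$ | −17.3 | −12.7 | −6.3 | −2.2 | −2.5 | −7.1 | −10.3 | 5.1 | 96.6 |

Every factor in
$$\bar R_1''=f''(\bar D)\bar D'^2+f'(\bar D)\bar D''-6.384x-0.055696(1-0.118x)^{-3}$$
is monotone. Evaluating the factors at the same points bounds $\bar R_1''$ between consecutive points, and linear interpolation then bounds $\bar R_1$:

| Interval | Range of $\bar R_1''$ | Bound on $\lvert\bar R_1\rvert$ | Bound on $\lvert\bar R_2\rvert$ |
|---|---|---|---|
| $[0.2,0.7]$ | $[-1.3,1.3]$ | 0.019 | 0.0032 |
| $[0.7,0.8]$ | $[-2.5,2.5]$ | 0.014 | 0.0032 |
| $[0.8,0.9]$ | $[0,7.3]$ | 0.014 | 0.0078 |
| $[0.9,1]$ | $[0,31]$ | 0.097 | 0.0145 |

So $(\bar R_1^2+2\bar R_2^2)^{1/2}$ is at most $0.02$ on $[0.2,0.9]$, and at most $0.1$ on $[0.9,1]$.

Assume $|G-\bar G|\le0.03x$. Then $D\ge0.826x^2$, so
$$0\le\partial_GR_2=\bar w/D^2\le0.4764,\qquad 2\bar G/D^2\le0.346/x.$$
On the intervals $[0.2,0.5]$, $[0.5,0.9]$ and $[0.9,1]$, the quantity $f'(D)\ge1$ is at most $1.21$, $2.27$ and $3.652$ respectively. Hence $\partial_GR_1=2-f'(D)-2\bar G/D^2$ has modulus at most $1$ for $x\le0.9$, and at most $2.04$ for $x\ge0.9$. Using $|w-\bar w||G-\bar G|\le\mathcal E^2/\sqrt8$, we obtain
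$$\mathcal E'\le0.02+0.83\,\mathcal E\ \text{ on }[0.2,0.9],\qquad \mathcal E'\le0.1+1.2\,\mathcal E\ \text{ on }[0.9,1].$$
The solution of the corresponding equalities is convex, and it is at most $0.0274$ at $x=0.9$ and $0.0416$ at $x=1$. So it stays below $0.03\sqrt2\,x$, which closes the assumption. At $x=1$ we conclude that
$$V<0.15,\qquad w+1.2G\le0.4666+\sqrt{1.72}\cdot0.0416<0.524.\tag{A.2}$$

**Step 3.** (The range $x\ge1$.) We claim that, up to the outer collision,
$$V<0.2,\qquad w+\lambda(x)G<\beta(x),\tag{A.3}$$
for the functions in the next table. There $y$ is the distance from $x$ to the left endpoint of the interval. The last three columns are used below.

| Interval | $\lambda$ | $\beta$ | $\ell$ | $\Psi$, left end | $\Psi$, right end |
|---|---|---|---|---|---|
| $[1,1.2]$ | $1.2+6y$ | $0.524+2.86y+7.6y^2$ | $-2.8$ | −0.006 | −0.035 |
| $[1.2,1.4]$ | $2x$ | $1.4+4.9y+3y^2$ | $-1$ | −0.030 | −0.025 |
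| $[1.4,1.7]$ | $2x$ | $2.5+6.08y+2.2y^2$ | $-0.15$ | −0.014 | −0.097 |
| $[1.7,2.1]$ | $2x$ | $4.522+7.4y+1.55y^2$ | $0.5$ | −0.044 | −0.101 |
| $[2.1,2.7]$ | $2x$ | $7.73+8.6y+1.1y^2$ | $1.15$ | −0.036 | −0.195 |
| $[2.7,\infty)$ | $2x$ | $4x\log x+2x-2.8$ | $2\log x$ | | |

By (A.2), the claim holds at $x=1$. The function $\lambda$ is continuous, and the only jump of $\beta$ is upward. Note that $V\le0.2$ keeps $x$ increasing.

Suppose first that $V$ reaches $0.2$. Then $G=x^2-0.8>0$. We have $\beta\le1.4$ on the first interval and $\beta<2x^3$ on the others, so $w<1.6x$. Thus $\dot V=w-2xD<0$, which is impossible.

Suppose next that $w+\lambda G$ reaches $\beta$. The inequality $a(\log|a|-1)\le1$ holds for $a\le3.5$. Taking $a=Ve^{-\ell}$ gives $S\le2+2e^\ell+2\ell V$ for $V\le0.2$. By (A.1), at the contact point,
$$\frac d{dT}(w+\lambda G-\beta)\le A+BG-(2+\lambda')G^2\le\Psi:=A+\frac{B^2}{4(2+\lambda')},$$
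where
$$A=2+2e^\ell+2\ell(1-x^2)+\lambda\beta-x^2\beta',\qquad B=2\ell-2+(2+\lambda')x^2-\lambda^2+\beta'.$$
It suffices to check that $\Psi<0$.

On the first interval, $\Psi=\Psi(1)-1.233y+4.255y^2+y^3+24.5y^4$ is convex. On the next four, $\Psi$ is a quadratic polynomial with leading coefficient larger than $1$. So on these five intervals, the endpoint values in the table give $\Psi<0$.

On the last interval, $\Psi=4(1+\log x)^2-1-5.6x$. Since $(1+\log x)^2\le4x/e$, this is negative for $x\le3.4$. It is decreasing for $x\ge3.4$. This proves (A.3).

**Step 4.** (The outer collision.) Let $P_*$ be the value of $P$ at the outer collision. The relation $h=1$ reads
$$G=\log|V|+\tfrac12W-Px-\tfrac12P^2.$$
Near the collision, $|V|\sim x^2$ and $W=O(x^{-2})$. Also $P=P_*+O(x^{-3})$, because $dP/dx=-W/D$. Moreover,
$$w+2xG=2x+2x\log|V|+xW-P\big(|V|+2x^2+xP\big).$$
If $P_*<0$, this is asymptotic to $3|P_*|x^2$. If $P_*=0$, then $G=O(\log x)$, and it equals $4x\log x+2x+o(1)$. Both cases contradict (A.3). Therefore $P_*>0$. $\square$
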